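\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\dist}[1]{\lVert #1\rVert}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bh}{\mathbf h}
\newcommand{\ff}{\mathbf f}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\bg}{\boldsymbol\gamma}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\cov}{cov}

\title[Prime denominators on nondegenerate manifolds]
{Metric Diophantine approximation with prime denominators on
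nondegenerate manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $n\ge2$ and $\tau_n=\min\{1/n,\,8/(9n-8)\}$. We prove that, for almost
every point $\by$ of any smooth nondegenerate submanifold of $\RR^n$ and
every $\varepsilon>0$, there are infinitely many primes $p$ with
\[
\max_{1\le i\le n}\dist{py_i}<p^{-\tau_n+\varepsilon}.
\]
An arbitrary inhomogeneous shift is allowed. For $n\le8$ the exponent is
Dirichlet's, and cannot be improved even with unrestricted denominators.
In every dimension it exceeds eight ninths of Dirichlet's exponent.
We show that the rational points near a curve are shared evenly among
almost all denominators. Their variance is controlled by a lattice attached
to a pair of points of the curve. We bound the mean height of this lattice
by a descent through the orders of contact, using a different moment at
each order. An upper-bound sieve then gives the almost-everywhere statement.
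\end{abstract}
\maketitle

\section{Introduction}

Let $U\subset\RR^d$ be open. A $C^\infty$ map $\ff:U\to\RR^n$ is
\emph{nondegenerate} if its partial derivatives of positive order span
$\RR^n$ at almost every point. By Dirichlet's theorem and the work of
Kleinbock and Margulis \cite{KM}, the exponent of simultaneous
approximation of $\ff(\bx)$ is exactly $1/n$ for almost every $\bx$.
One expects that restricting the denominators to primes does not change
this exponent.

For independent coordinates, metric approximation by primes was settled by
Harman \cite{Harman} and Jones \cite{Jones}. On proper submanifolds the
published results concern special curves, and restrict numerators as well
as the denominator. Harman and Jones \cite{HJ} considered the curves
$(x,x^\lambda)$. Baier and Ghosh \cite{BG} obtained the exponent $1/5$ on
irrational lines through the origin with two prime variables, and Jiang
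\cite{Jiang} raised it to $1/3$. For power curves and two prime variables,
Jiang \cite{Jiang2} has since reached $1/2$. These arguments depend on the
linear or multiplicative form of the curve.

We restrict only the denominator, and treat all nondegenerate manifolds. Put
\[
\tau_n=\frac1n\quad(2\le n\le8),\qquad \tau_n=\frac8{9n-8}\quad(n\ge8).
\]

\begin{theorem}\label{thm:main}
Let $n\ge2$, let $\ff:U\to\RR^n$ be smooth and nondegenerate, and let
$\bg\in\RR^n$. For almost every $\bx\in U$ and every $\varepsilon>0$, there
are infinitely many primes $p$ such that
\begin{equation}\label{eq:main}
\dist{p\,\ff(\bx)-\bg}<p^{-\tau_n+\varepsilon}.
\end{equation}
\end{theorem}

For $\bg=0$ this proves the expected result in all dimensions $n\le8$, in
particular for the curves $(x,x^2,\ldots,x^n)$. For $n\ge9$ we fall short
of the expected exponent $1/n$, by less than one ninth of its value.
The theorem is deduced from the case of curves, where it rests on a
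quantitative form of the following statement.

\begin{theorem}\label{thm:almostall}
Let $I$ be a compact interval, let $\ff:I\to\RR^n$ be smooth with
$\det(\ff',\ldots,\ff^{(n)})\ne0$ on $I$, and let $0<\tau<\tau_n$.
There is $c>0$ such that, for each $\bg\in\RR^n$, all but $O(Q^{1-c})$
positive integers $q\le Q$ satisfy $\dist{q\ff(x)-\bg}<q^{-\tau}$ for some
$x\in I$.
\end{theorem}

Near $\tau=1/n$, a denominator $q$ is expected to carry only about
$q^{1/n}$ such rational points. Bounding the variance of this number
amounts to counting near coincidences modulo one between the critical
values of two integer combinations of $f_1,\ldots,f_n$. These are short
vectors in a lattice of rank $2n+1$ which depends on the two critical points
$x_1,x_2$. As in the work of Beresnevich and Yang \cite{BY} and of Schindler,
Srivastava and Technau \cite{SST}, quantitative nondivergence lets us discard
a small set of parameters $x$. We cannot discard exceptional \emph{pairs}
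$(x_1,x_2)$ from a variance, so their total contribution must be estimated.

To do this we use the height functions and the integral inequalities of
Eskin, Margulis and Mozes \cite[\S5]{EMM}, but not along a fixed flow. We
consider norms adapted to contact of order $\kappa=2,\ldots,7$. The removal
of bad values of $x_1$ and $x_2$ separately bounds each height pointwise.
This converts a small moment at order $\kappa+1$ into a larger moment, which
an averaging inequality then carries to order $\kappa$. The direction of each
averaging step is chosen according to the extremal sublattice. At order two
we arrive at the first moment, in Proposition~\ref{prop:height}. The final
passage from a first moment over primes to full measure, by means of an
upper-bound sieve, follows the strategy of \cite{HJ,BG,Jiang}.

We write $e(t)=\exp(2\pi it)$, and $\dist{\by}$ for the distance from $\by$
to the integer lattice in the supremum norm. Single bars denote Euclidean
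norm or Lebesgue measure. The covolume $\cov W$ of a lattice is taken in its
real span, and the zero lattice has covolume one. The letter $c$ denotes a
positive constant which may change from line to line.

\section{The dynamical input and the lattice of pairs}

Until the last paragraph of the paper, $I$ and $\ff=(f_1,\ldots,f_n)$ are as
in Theorem~\ref{thm:almostall}, and $R$ is a parameter tending to infinity.
We use the following case of \cite[Theorem~5.2]{KM}.

\begin{lemma}[Kleinbock--Margulis]\label{lem:KM}
Let $J$ be an interval, let $M:J\to\mathrm{GL}_\ell(\RR)$ have polynomial
entries of degree at most $d$, and let $0<\eta\le\rho\le1/\ell$. Suppose that
$\sup_{x\in J}\cov(M(x)W)\ge\rho$ for every sublattice $W\subset\ZZ^\ell$.
Then the set of $x\in J$ for which $M(x)\ZZ^\ell$ has a nonzero vector of
length less than $\eta$ has measure $\ll(\eta/\rho)^c|J|$. The constants
depend only on $\ell$ and $d$.
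\end{lemma}

\begin{lemma}\label{lem:generic}
Let $g_1,\ldots,g_\ell$ be smooth functions with nonvanishing Wronskian on
$I$, and fix $\epsilon>0$. For all $x\in I$ outside a set of measure
$O(R^{-c})$, every nonzero integer combination $P$ of the $g_i$ satisfies
\begin{equation}\label{eq:generic}
\max_{0\le j<\ell}R^{-b_j}|P^{(j)}(x)|\ge R^{-\bar b-\epsilon}
\end{equation}
for all $-10\le b_0\le\cdots\le b_{\ell-1}\le10$. Here $\bar b$ is the mean
of the $b_j$.
\end{lemma}

\begin{proof}
By passing to a finite net, it suffices to treat one tuple $(b_j)$, with
$\epsilon/2$ in place of $\epsilon$. Put
$M(x)=(R^{\bar b-b_j}g_i^{(j)}(x))_{j,i}$, and divide $I$ into intervals $J$
of length $\asymp R^{-\epsilon/(4\ell^2)}$. On each $J$, replacing the $g_i$
by Taylor polynomials of large fixed degree multiplies $M(x)$ on the left by
$1+O(R^{-1})$. Hence Lemma~\ref{lem:KM} is applicable.

Let $W$ have basis $P_1,\ldots,P_k$, with Wronskian $\Omega$. Since the $b_j$
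are nondecreasing, the minor formed by the first $k$ rows gives
$\cov(M(x)W)\ge|\Omega(x)|$. At any point of $I$, the real span of $W$ has a
basis with distinct orders of vanishing less than $\ell$. Thus $\Omega$
vanishes there to order at most $\ell^2$. By compactness of $I$ and of the
Grassmannian, together with $\cov W\ge1$, some derivative of $\Omega$ of order
at most $\ell^2$ is $\gg1$ at that point. Taylor's formula gives
$\sup_J|\Omega|\gg|J|^{\ell^2}\gg R^{-\epsilon/4}$. Apply Lemma~\ref{lem:KM}
with $\rho\asymp R^{-\epsilon/4}$ and $\eta\asymp R^{-\epsilon/2}$, and sum
over $J$.
\end{proof}

The lemma applies to both systems $(1,f_1,\ldots,f_n)$ and
$(f_1',\ldots,f_n')$. Letting $\epsilon\to0$ sufficiently slowly, we obtain
closed sets $G=G(R)\subset I$, with $|I\setminus G|\to0$, on which
\eqref{eq:generic} holds for both systems with $\epsilon=o(1)$. Let $G_u$ be
the set of points of $I$ within $R^{-u}$ of $G$.

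Put $D=2n+1$. Let $\Lambda\cong\ZZ^D$ be the group of triples $(h,P_1,P_2)$
with $h\in\ZZ$ and $P_1,P_2\in\ZZ f_1+\cdots+\ZZ f_n$. For
$\bx=(x_1,x_2)\in I^2$, $0\le u\le1$ and $2u\le y\le(n+1)u$, give
$\Lambda\otimes\RR$ the Euclidean norm with orthonormal coordinates
\begin{equation}\label{eq:norm}
R^y\bigl(h+P_1(x_1)+P_2(x_2)\bigr),\qquad
R^{(y-ju)_+}P_i^{(j)}(x_i)\quad(i=1,2,\ 1\le j\le n).
\end{equation}
The coefficients of $P_1$ and $P_2$ are bounded by a constant times this
norm. Taylor's formula and the condition $y\le(n+1)u$ therefore give two
stability properties. Moving $\bx$ by $O(R^{-u})$ changes the norm by a
bounded factor. Moving $\bx$ by $O(R^{t-u})$ and $(u,y)$ by $O(t)$ changes it
by a factor $\ll R^{O(t)}$.

The covolume of $\Lambda$ is $\asymp R^{v}$, where
$v=y+2\sum_{j\ge1}(y-ju)_+$. For an integer $\kappa$,
\begin{equation}\label{eq:volume}
v=\kappa^2u+(2\kappa+1)s\qquad\text{if }y=\kappa u+s,\quad 0\le s\le u.
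\end{equation}
Define the normalized heights
\[
\alpha_k(\bx;u,y)=R^{kv/D}
\max_{\substack{W\subset\Lambda\\ \operatorname{rank}W=k}}\frac1{\cov W}
\qquad(0\le k\le D).
\]
Let $\theta_k$ be the concave function of $k$ which is linear on $[0,n]$ and
on $[n,D]$, with $\theta_0=\theta_D=0$ and $\theta_n=n/D$. Fix an integer
$N\ge n$, to be chosen in Proposition~\ref{prop:height}, and put
\[
c_\kappa=\kappa-\frac1N\binom\kappa2 .
\]
For $2\le\kappa\le\min\{n+1,7\}$ and $m\ge1$, let $\cB(\kappa,m,\delta)$ be
the assertion that, for every $k$ and every fixed $u\in[0,1]$,
\begin{equation}\label{eq:B}
\left(\int_{G_u^2}\alpha_k(\bx;u,\kappa u)^{1/m}\,d\bx\right)^m
\le R^{(c_\kappa-\delta)\theta_ku+o(1)}.
\end{equation}

\begin{lemma}\label{lem:cap}
The assertion $\cB(\kappa,m,0)$ always holds. If $m\le m'$, then
$\cB(\kappa,m',\delta)$ implies $\cB(\kappa,m,\delta m/m')$.
\end{lemma}

\begin{proof}
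We prove the pointwise bound
\begin{equation}\label{eq:cap}
\alpha_k(\bx;u,\kappa u)\le R^{c_\kappa\theta_ku+o(1)}\qquad(\bx\in G_u^2).
\end{equation}
By stability we may assume that $\bx\in G^2$. Given $W$ of rank $k$, let $W_0$
be its intersection with $\{P_2=0\}$, and let $W_1$ be its projection to the
$n$ coordinates $R^{(y-ju)_+}P_2^{(j)}(x_2)$. Then
$\cov W\ge\cov W_0\cov W_1$. The two ranks add up to $k$, and that of $W_1$
is at most $n$. By \eqref{eq:generic}, nonzero vectors of $W_0$ and $W_1$
have lengths at least $R^{u\lambda_0-o(1)}$ and $R^{u\lambda_1-o(1)}$
respectively, where
\[
\lambda_0=\frac1{n+1}\binom{\kappa+1}2\ \ge\ \lambda_1=\frac1n\binom\kappa2 .
\]
Minkowski's theorem gives $\cov W\ge R^{u\lambda(k)-o(1)}$, with
$\lambda(k)=\lambda_1\min\{k,n\}+\lambda_0(k-n)_+$. Evaluation at $k=0,n,D$
shows that
\[
\frac{\kappa^2k}D-\lambda(k)
=\left(\kappa-\frac1n\binom\kappa2\right)\theta_k\le c_\kappa\theta_k.
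\]
This proves \eqref{eq:cap} and the first assertion. For the second, apply
\eqref{eq:cap} to the factor $\alpha_k^{1/m-1/m'}$ of the integrand.
\end{proof}

\section{Expansion estimates in two variables}

This section describes the effect of a change of scale on one sublattice.
Lemma~\ref{lem:weights} bounds the rate of expansion outside a curve, outside
a finite set, and everywhere. Lemma~\ref{lem:expansion} combines the three
rates into a moment estimate.

Fix $\kappa\ge2$. Let $\mathcal V$ be the space of real polynomials
$p(\mathbf z)=p_1(z_1)+p_2(z_2)$ of degree at most $\kappa$. It has dimension
$2\kappa+1$, and we declare $1$ and the $z_i^j/j!$ orthonormal. Define
\[
U_{\bxi}\,p(\mathbf z)=p(\mathbf z+\bxi),\qquad
A_T\,p(\mathbf z)=T^\kappa p(\mathbf z/T),
\]
so that $A_TU_{\bxi/T}=U_{\bxi}A_T$. These operators act on
$\bigwedge^r\mathcal V$. A vector has \emph{weight} $w$ if $A_T$ multiplies it
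by $T^w$. Write $\ba_w(\bxi)$ for the component of $U_{\bxi}\ba$ of weight $w$.
For $1\le r\le2\kappa+1$, put $\Gamma_2=\lfloor(r-1)^2/4\rfloor$ and
\begin{align*}
\Gamma_1&=\tbinom r2,&\Gamma_0&=r\kappa-\tbinom r2&&(r\le\kappa+1),\\
\Gamma_1&=\tbinom{\kappa+1}2+\tbinom{r-\kappa-1}2,&
\Gamma_0&=\kappa^2-\tbinom{2\kappa+1-r}2&&(r\ge\kappa+1).
\end{align*}
Then $\Gamma_2\le\Gamma_1\le\Gamma_0$.

\begin{lemma}\label{lem:weights}
Every weight of $\bigwedge^r\mathcal V$ is at least $\Gamma_2$. For a nonzero
decomposable $\ba\in\bigwedge^r\mathcal V$, put
\[
Z_i=\{\bxi\in\RR^2:\ba_w(\bxi)=0\text{ for all }w\ge\Gamma_i\}.
\]
Then $Z_1$ is finite and $Z_0$ is a proper algebraic subset of $\RR^2$.
\end{lemma}

\begin{proof}
The weights of $\mathcal V$ are $0,0,1,1,\ldots,\kappa-1,\kappa-1,\kappa$, and
the first $r$ of them sum to $\Gamma_2$.

Let $w$ be the largest weight with $\ba_w(\bxi)\ne0$. The vector $\ba_w(\bxi)$
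is the limit of $T^{-w}A_TU_{\bxi}\ba$. It is therefore decomposable, and
represents a graded subspace $L\subset\mathcal V$. Suppose that $w$ is
constant along a smooth arc through $\bxi$ with velocity $\mathbf v\ne0$. The
derivation induced by $\partial_{\mathbf v}$ raises weights by one.
Differentiating the identity $\ba_{w+1}=0$ along the arc shows that this
derivation annihilates $\ba_w(\bxi)$. Hence $\partial_{\mathbf v}L\subset L$.

By symmetry assume that $v_1\ne0$. Then $L\cap\RR[z_1]$ consists of the
polynomials of degree less than $i$, for some $0\le i\le\kappa+1$. The image of
$L$ modulo $\RR[z_1]$ has $r-i$ distinct weights in $[0,\kappa-1]$. Thus
\[
w\ge i\kappa-\binom i2+\binom{r-i}2=\binom r2+i(\kappa+1-r)\ge\Gamma_1.
\]
An infinite real algebraic set contains a smooth arc, and $w$ is constant on
some subarc. So $Z_1$ is finite.

Where $w$ takes its largest value it is locally constant, and $L$ is invariant
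under both partial derivatives. Then $i\ge1$, and the image of $L$ is spanned
by $z_2,\ldots,z_2^{r-i}$. Hence
\[
w=i\kappa-\binom i2+(r-i)(\kappa-1)-\binom{r-i}2 .
\]
This is concave in $i$, and equals $\Gamma_0$ at both ends of the range
$\max\{1,r-\kappa\}\le i\le\min\{r,\kappa+1\}$. So $Z_0\ne\RR^2$.
\end{proof}

\begin{lemma}\label{lem:expansion}
Let $m\ge1$. Put $g_0=0$, and $g_r=\min\{\Gamma_0,\Gamma_1+m,\Gamma_2+2m\}$ for
$1\le r\le2\kappa+1$. For $\epsilon>0$, $T\ge1$ and every nonzero decomposable
$\ba\in\bigwedge^r\mathcal V$,
\[
\int_{[0,1]^2}|A_TU_{\bxi}\ba|^{-1/m}\,d\bxi
\ll_{\kappa,m,\epsilon}T^{\epsilon-g_r/m}|\ba|^{-1/m}.
\]
\end{lemma}

\begin{proof}
Assume that $r\ge1$ and $|\ba|=1$. Divide $[0,1]^2$ into $B^2$ equal closed
squares, where $B$ is a large integer. The sets $Z_i$ are defined by
polynomials of bounded degree, so for $i=0,1$ the set $Z_i$ meets at most
$CB^{1-i}$ squares, with $C=C(\kappa)$. The unit decomposable vectors form a
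compact set. Consequently there is $\eta=\eta(B)>0$, independent of $\ba$,
such that the same bound holds for
\begin{equation}\label{eq:nearzero}
\{\bxi\in[0,1]^2:|\ba_w(\bxi)|\le\eta\text{ for all }w\ge\Gamma_i\}.
\end{equation}

It suffices to take $T=B^J$ with $J$ an integer. For each $\bxi$, let $j_i$ be
the largest integer $j\in[0,J]$ for which $\max_wB^{jw}|\ba_w(\bxi)|$ is
attained at a weight less than $\Gamma_i$; put $j_i=0$ if there is none. Then
$j_1\le j_0$, and
\begin{equation}\label{eq:growth}
|A_TU_{\bxi}\ba|\gg_B B^{\Gamma_2j_1+\Gamma_1(j_0-j_1)+\Gamma_0(J-j_0)}.
\end{equation}
If $0\le j\le j_i-\omega$, the components of $A_{B^j}U_{\bxi}\ba$ of weight at
least $\Gamma_i$ are at most $B^{-\omega}$ times its norm. Write
$\bxi=\bxi_j+B^{-j}\bxi'$, where $\bxi_j\in B^{-j}\ZZ^2$ and
$\bxi'\in[0,1)^2$. Then
\[
A_{B^j}U_{\bxi}\ba=U_{\bxi'}\bigl(A_{B^j}U_{\bxi_j}\ba\bigr).
\]
For a suitable $\omega=\omega(B)\ge1$, the point $\bxi'$ therefore belongs to
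the set \eqref{eq:nearzero} for the normalization of $A_{B^j}U_{\bxi_j}\ba$.

Consider the points with prescribed $j_0,j_1$. Within a square of side
$B^{-j}$ they meet at most $C$ subsquares if $j\le j_1-\omega$, and at most
$CB$ if $j\le j_0-\omega$. Their measure is thus
$\ll_BC^JB^{-2j_1-(j_0-j_1)}$. Together with \eqref{eq:growth}, this bounds
the integral by $O_B((J+1)^2C^JT^{-g_r/m})$. Choose $B$ with $B^\epsilon>2C$.
\end{proof}

We shall use the following values. The last column is computed from the
definition of $g_r$.
\begin{equation}\label{eq:table}
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c|l}
\kappa&m_\kappa&\sigma_\kappa&g_1,\ldots,g_{2\kappa+1}\text{ for }m=m_\kappa\\ \hline
2&1&1&1,\,2,\,3,\,4,\,4\\
3&11/5&8/5&2.2,\,3.2,\,5.2,\,6,\,8,\,9,\,9\\
4&7/2&13/6&3.5,\,4.5,\,6.5,\,9,\,10,\,13,\,14.5,\,16,\,16\\
5&5&8/3&5,\,6,\,8,\,11,\,14,\,15,\,19,\,21,\,23,\,25,\,25\\
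6&7&13/4&7,\,8,\,10,\,13,\,17,\,20,\,21,\,26,\,29,\,31,\,34,\,36,\,36
\end{array}
\end{equation}
Let $g$ be the piecewise linear interpolation of $g_0,\ldots,g_{2\kappa+1}$.
In every row its slopes lie in $[0,7]$. Moreover, $g_r\ge\sigma_\kappa r$ for
$r\le\max\{\kappa,3\}$, while $2g_r\ge\kappa+1+(\kappa-1)r$ for
$r\ge\max\{\kappa,3\}$. Hence
\begin{equation}\label{eq:tent}
g(\mu)\ge\min\left\{\sigma_\kappa\mu,\ \frac{\kappa+1+(\kappa-1)\mu}2\right\}
\qquad(0\le\mu\le2\kappa+1).
\end{equation}

\section{Descent through the orders of contact}

Fix $2\le\kappa\le\min\{n,6\}$, and take $m=m_\kappa$ and
$\sigma=\sigma_\kappa$ from \eqref{eq:table}. On the triangle
$0\le s\le u\le1$, define
\[
\cM_k(u,s)=m\limsup_{R\to\infty}\,\log_R
\int_{G_u^2}\alpha_k(\bx;u,\kappa u+s)^{1/m}\,d\bx .
\]
These functions are finite and Lipschitz continuous. This follows from
stability, since $G_{u-t}^2$ is covered by boundedly overlapping squares of
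side $\asymp R^{t-u}$, each containing a square of side $\asymp R^{-u}$ in
$G_u^2$. Also $\cM_0,\cM_D\le0$. Lemma~\ref{lem:step} compares nearby points
of the triangle. Proposition~\ref{prop:descent} uses it to pass from the side
$s=u$ to the side $s=0$.

\begin{lemma}\label{lem:step}
Let $0<k<D$, $0<8t\le u-s$ and $0<\mu\le2\kappa+1$. With a constant $C$
depending only on $n$, either
\begin{equation}\label{eq:alt1}
\cM_k(u,s)\le\tfrac12\bigl(\cM_{k-i}(u,s)+\cM_{k+i}(u,s)\bigr)+Ct
\end{equation}
for some $1\le i\le\min\{k,D-k\}$, or
\begin{equation}\label{eq:alt2}
\cM_k(u,s)\le\cM_k(u-t,s+\zeta t)
+t\left(\frac kD\bigl(\kappa^2-(2\kappa+1)\zeta\bigr)-g(\mu)+\zeta\mu\right)
\end{equation}
for some $\zeta\in[0,7]$.
\end{lemma}

\begin{proof}
Put $T=R^t$, $u_0=u-t$ and $y=\kappa u+s$. Call the norm with parameters
$(u,y)$ \emph{fine}, and that with parameters $(u_0,\kappa u_0+s+\zeta t)$
\emph{$\zeta$-coarse}. Partition $I^2$ into squares with side between
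$\frac14R^{-u_0}$ and $\frac12R^{-u_0}$. Let $\Sigma$ be one of them which meets
$G_u^2$. For large $R$ it lies in $G_{u_0}^2$. At each $\bx\in\Sigma$, choose a
primitive sublattice of rank $k$ with least fine covolume.

Suppose first that two different sublattices $W,W'$ are chosen. The fine norms
on $\Sigma$ agree up to $R^{O(t)}$, and
\[
\cov(W\cap W')\cov(W+W')\le\cov W\cov W'
\]
by \cite[Lemma~5.6]{EMM}. For some $i\ge1$, the fine heights therefore satisfy
\begin{equation}\label{eq:case1}
\alpha_k^2\le R^{O(t)}\alpha_{k-i}\alpha_{k+i}\qquad\text{throughout }\Sigma.
\end{equation}

Now suppose that the same $W$ is chosen throughout $\Sigma$. Let $\bx^0$ be the
lower left corner, and write $\bx=\bx^0+R^{-u_0}\bxi$. To a vector
$(h,P_1,P_2)$ attach the Taylor polynomial $\ba\in\mathcal V$ of degree
$\kappa$ of
\[
\mathbf z\longmapsto R^{\kappa u_0+s}
\bigl(h+P_1(x_1^0+R^{-u_0}z_1)+P_2(x_2^0+R^{-u_0}z_2)\bigr),
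\]
and the vector $\bb=(P_i^{(j)}(x_i^0))_{\kappa<j\le n}$. Its $\zeta$-coarse norm
at $\bx^0$ is $|(T^\zeta\ba,\bb)|$. Its fine norm at $\bx$ is
\[
(1+O(T^{-1}))\,|(A_TU_{\bxi}\ba,\bb)|.
\]
Indeed, the weighted Taylor remainders have relative size
$O(R^{y-(\kappa+1)u_0}+R^{-u_0})$, and both exponents are at most $-t$ because
$8t\le u-s$.

Diagonalize the quadratic forms $|\ba|^2$ and $|\bb|^2$ simultaneously on
$W\otimes\RR$. This gives a real basis with the same exterior product as a
basis of $W$, whose components $\ba_1,\ldots,\ba_k$ are orthogonal, as are
$\bb_1,\ldots,\bb_k$. Define $\zeta_i\in[-\infty,\infty]$ by
$T^{\zeta_i}=|\bb_i|/|\ba_i|$, and order the basis so that the $\zeta_i$ are
nondecreasing. Put $\zeta_0=-\infty$, and $\zeta_i=\infty$ for $i>k$. If
\begin{equation}\label{eq:admissible}
\zeta\in[0,7],\qquad \zeta_r\le\zeta\le\zeta_{r+1},
\end{equation}
then the $\zeta$-coarse covolume of $W$ is
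$\asymp T^{\zeta r}\prod_{i\le r}|\ba_i|\prod_{i>r}|\bb_i|$. Expansion of the
Gram determinant shows that its fine covolume is
\[
\gg|A_TU_{\bxi}(\ba_1\wedge\cdots\wedge\ba_r)|\prod_{i>r}|\bb_i|.
\]
Lemma~\ref{lem:expansion} and the stability of the coarse norm give
\begin{equation}\label{eq:case2}
\int_\Sigma(\cov_{\rm fine}W)^{-1/m}\,d\bx
\le T^{-(g_r-\zeta r)/m+o(1)}\int_\Sigma(\cov_{\rm coarse}W)^{-1/m}\,d\bx .
\end{equation}

We can satisfy \eqref{eq:admissible} in such a way that
\begin{equation}\label{eq:choice}
g_r-\zeta r\ge g(\mu)-\zeta\mu.
\end{equation}
To see this, let $l=\lceil\mu\rceil$. If $0\le\zeta_l\le7$, take
$\zeta=\zeta_l$. Both $r=l-1$ and $r=l$ are then allowed, and one of them
satisfies \eqref{eq:choice} because $g$ is linear between them. If
$\zeta_l<0$, take $\zeta=0$; then $r\ge\mu$, and $g$ is nondecreasing. If
$\zeta_l>7$, take $\zeta=7$; then $r<\mu$, and the slopes of $g$ are at most
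$7$.

Finally, sum over the squares. Apply Cauchy's inequality to those satisfying
\eqref{eq:case1}, and group the others by the value of $\zeta$, using a finite
net whose mesh tends to zero after $R\to\infty$. By \eqref{eq:volume}, the fine
and coarse values of $v$ differ by $t(\kappa^2-(2\kappa+1)\zeta)$. Thus
$\cM_k(u,s)$ is at most the largest of the right-hand sides of
\eqref{eq:alt1} and \eqref{eq:alt2}.
\end{proof}

\begin{proposition}\label{prop:descent}
Suppose that $0\le\delta\le c_\kappa$, $0\le\delta'\le c_{\kappa+1}$, and
\begin{equation}\label{eq:conditions}
(\sigma+1)\delta\le\sigma(2\kappa+\delta')-\kappa(\kappa-1)
+\frac\kappa N\left(\sigma-\frac{\kappa-1}2\right),\qquad
\delta\le2+\frac{\kappa-1}{\kappa+1}\,\delta'.
\end{equation}
Then $\cB(\kappa+1,m,\delta')$ implies $\cB(\kappa,m,\delta)$.
\end{proposition}

\begin{proof}
Put $\psi=c_\kappa-\delta$ and $\psi'=c_{\kappa+1}-\delta'$. Since
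$c_{\kappa+1}-c_\kappa=1-\kappa/N$ and
$(\kappa-1)c_{\kappa+1}=(\kappa+1)(c_\kappa-1)$, the conditions
\eqref{eq:conditions} are equivalent to
\begin{equation}\label{eq:psi}
\kappa^2-\psi\le\sigma(2\kappa+1-\psi'+\psi),\qquad
(\kappa-1)\psi'\le(\kappa+1)(1+\psi).
\end{equation}
Set $\mu_k=(2\kappa+1)k/D-(\psi'-\psi)\theta_k$. As $0\le\psi\le\kappa$ and
$0\le\psi'\le\kappa+1$, we have $0<\mu_k<2\kappa+1$ for $0<k<D$. We claim that
\begin{equation}\label{eq:gain}
g(\mu_k)\ge\kappa^2k/D-\psi\theta_k.
\end{equation}
The minorant in \eqref{eq:tent} is concave, so it suffices to check the
inequality for this minorant at $k=0,n,D$. At $k=0$ both sides vanish. At
$k=D$ it holds because $\sigma\ge\kappa/2$. At $k=n$ the two branches of the
minimum are covered by the two inequalities \eqref{eq:psi}, since $n/D<1/2$.

For $\epsilon>0$, consider
\[
F_k(u,s)=\cM_k(u,s)-\theta_k\bigl(\psi(u-s)+\psi's\bigr)
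-\epsilon k(D-k)-\epsilon u.
\]
Suppose that its maximum $F^*$, over all $k$ and the whole triangle, is
positive. At a point where it is attained we have $0<k<D$, and $s<u$ by
$\cB(\kappa+1,m,\delta')$. Apply Lemma~\ref{lem:step} there with $\mu=\mu_k$,
taking $t$ so small that also $Ct<\epsilon$. If \eqref{eq:alt1} holds, the
concavity of $\theta_k$ gives $F^*\le F^*+Ct-\epsilon i^2<F^*$. If
\eqref{eq:alt2} holds, the terms containing $\zeta$ cancel by the choice of
$\mu_k$, and \eqref{eq:gain} gives $F^*\le F^*-\epsilon t$. Both are
impossible. Hence $F^*\le0$. Take $s=0$ and let $\epsilon\to0$.
\end{proof}

\begin{proposition}\label{prop:height}
Put $\psi_n=2/(n+1)$ for $n\le8$, and $\psi_n=(4n-16)/(9n)$ for $n\ge8$. Then
\[
\int_{G^2}\alpha_k(\bx;1,2)\,d\bx\le R^{\psi_nk/D+o(1)}\qquad(0\le k\le D).
\]
\end{proposition}

\begin{proof}
For $n\ge6$, take $N=\max\{n,8\}$ and apply Proposition~\ref{prop:descent}
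successively with
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccc}
\kappa&6&5&4&3&2\\ \hline
\delta'&0&10/7&2&15/8&(10+5/N)/9\\
\delta&2&20/7&3&(33+9/N)/13&(14+7/N)/9
\end{array}
\]
Each column satisfies the hypotheses on $\delta,\delta'$. These are linear in
$1/N$, so they need only be checked at $1/N=0$ and $1/N=1/8$. Each $\delta'$
after the first is at most $m_\kappa/m_{\kappa+1}$ times the preceding
$\delta$. Lemma~\ref{lem:cap} therefore supplies
$\cB(\kappa+1,m_\kappa,\delta')$ at every step. We end with $\cB(2,1,\delta)$,
where
\[
c_2-\delta=\frac{4N-16}{9N}\le\psi_n.
\]
For $n=4,5$, take $N=5$ and use $(\delta',\delta)=(0,\frac53)$, $(1,2)$,
$(\frac45,\frac32)$ at $\kappa=4,3,2$. This gives $c_2-\delta=\frac3{10}$. For
$n=2,3$, take $N=3$ and use $(\delta',\delta)=(0,\frac76)$ at $\kappa=2$. This
gives $c_2-\delta=\frac12$. In both cases $c_2-\delta\le\psi_n$. Now take $u=1$
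in \eqref{eq:B} and use $\theta_k\le k/D$.
\end{proof}

\section{A Fourier estimate for the variance over denominators}

Fix $0<\tau<\tau_n$. For large $Q$, set
\[
H=Q^\tau,\qquad R=(QH)^{1/2}.
\]
The definition of $\psi_n$ gives $\tau_n=(4-\psi_n)/(4n-2+\psi_n)$, and hence
\begin{equation}\label{eq:saving}
H^DR^{\psi_n-4}\le Q^{-c}.
\end{equation}
Let $\phi\ge0$ be smooth, even and supported on $[-1,1]$, with integral one.
Let $V\ge0$ be smooth, supported on $[1/2,3]$ and equal to one on $[1,2]$.
Define
\[
\Phi(\by)=H^n\sum_{\ba\in\ZZ^n}\prod_{i=1}^n\phi\bigl(H(y_i-a_i)\bigr)
=\sum_{\bh\in\ZZ^n}\widehat\Phi(\bh)e(\bh\cdot\by),\qquad
\widehat\Phi(\bh)=\prod_{i=1}^n\widehat\phi(h_i/H).
\]
We replace short arcs of the curve by the tangent segments
$\by(x,\xi)=\ff(x)+\xi\ff'(x)/R$, with $|\xi|\le1$. If $x+\xi/R\in I$, then
\begin{equation}\label{eq:tangent}
\by(x,\xi)=\ff(x+\xi/R)+O\bigl((QH)^{-1}\bigr).
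\end{equation}
For a measurable set $A\subset G$, put
\[
w_A(q)=\int_A\int_{-1}^1\phi(\xi)\,\Phi\bigl(q\by(x,\xi)-\bg\bigr)\,d\xi\,dx.
\]

\begin{proposition}\label{prop:variance}
Uniformly in $A\subset G$ and $\bg$,
\[
\sum_qV(q/Q)\bigl(w_A(q)-|A|\bigr)^2\ll Q^{1-c}.
\]
\end{proposition}

\begin{proof}
Writing $P=\bh\cdot\ff$, we have
\[
w_A(q)-|A|=\int_A\sum_{\bh\ne0}\widehat\Phi(\bh)e(-\bh\cdot\bg)\,
\widehat\phi\bigl(qP'(x)/R\bigr)e(qP(x))\,dx.
\]
Square this real quantity and apply Poisson summation in $q$. Fix a small
$\epsilon>0$. By rapid decay, with a total error $O(1)$ we may restrict to the
pairs $P_i=\bh_i\cdot\ff$ for which
\[
0<|\bh_i|\le HQ^\epsilon,\qquad |P_i'(x_i)|\le RQ^{\epsilon-1},\qquad
\dist{P_1(x_1)+P_2(x_2)}\le Q^{\epsilon-1}.
\]
Each pair contributes $O(Q)$. Since $R^2=QH$, it gives a nonzero vector of
$\Lambda$ whose norm \eqref{eq:norm}, with $(u,y)=(1,2)$, is at most
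$L\asymp HQ^\epsilon$. If $k\ge1$ successive minima are at most $L$, then
Minkowski's second theorem bounds the number of such vectors by
$O(L^kR^{-4k/D}\alpha_k(\bx;1,2))$. By Proposition~\ref{prop:height}, the sum to
be estimated is
\[
\ll1+Q^{1+o(1)}\sum_{k=1}^D\bigl(L^DR^{\psi_n-4}\bigr)^{k/D}.
\]
For sufficiently small $\epsilon$, the result follows from \eqref{eq:saving}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:almostall}]
Let $A$ be the part of $G$ in the middle third of $I$. Then $w_A(q)>0$ for all
but $O(Q^{1-c})$ integers $q\in[Q,2Q]$. For each such $q$, \eqref{eq:tangent}
gives $x\in I$ with $\dist{q\ff(x)-\bg}\ll Q^{-\tau}$. Use this with a slightly
larger $\tau$, and sum over dyadic ranges.
\end{proof}

\section{Completion of the metric argument}

Proposition~\ref{prop:variance} determines the first moment of
\[
F(x,\xi)=\sum_{p\text{ prime}}V(p/Q)\,\Phi\bigl(p\by(x,\xi)-\bg\bigr).
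\]
We must still show that this moment is not carried by a set of small measure.

\begin{lemma}\label{lem:sieve}
For every measurable $S\subset G\times[-1,1]$,
\[
\iint_S\phi(\xi)F(x,\xi)\,d\xi\,dx\ll\frac{|S|\,Q}{\log Q}+Q^{1-c}.
\]
\end{lemma}

\begin{proof}
Choose $\epsilon>0$ with $n\tau+(n+1)\epsilon<1$. Call $(x,\xi)$
\emph{regular} if
\[
\dist{\bh\cdot\by(x,\xi)}\ge Q^{\epsilon-1}\qquad\text{whenever }
0<|\bh|\le HQ^\epsilon.
\]
Suppose that $(x,\xi)$ is not regular and $x'=x+\xi/R\in I$. By
\eqref{eq:tangent}, some nonzero integer combination of $1,f_1,\ldots,f_n$ has
value $O(Q^{\epsilon-1})$ at $x'$, and its first $n$ derivatives there are
$O(HQ^\epsilon)$. The product of these bounds is a negative power of $Q$.
Lemma~\ref{lem:generic} shows that the irregular pairs have measure
$O(Q^{-c})$.

At a regular pair, Poisson summation gives
\begin{equation}\label{eq:typeI}
\sum_{q\equiv0\ (\mathrm{mod}\ d)}V(q/Q)\,\Phi\bigl(q\by(x,\xi)-\bg\bigr)
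=\frac{Q\widehat V(0)}d+O(1)\qquad(d\le Q^{\epsilon/2}).
\end{equation}
Indeed, the frequencies with $|\bh|>HQ^{\epsilon/2}$ are negligible, and the
other nonzero frequencies satisfy
$(Q/d)\dist{d\bh\cdot\by}\ge Q^{\epsilon/2}$. The summands are nonnegative, so
Selberg's upper-bound sieve \cite[Chapter~6]{IK} gives
$F(x,\xi)\ll Q/\log Q$.

For the irregular pairs, majorize $F$ by the sum $F^+$ over all integers $q$.
By Proposition~\ref{prop:variance} and Cauchy's inequality, the integral of
$\phi F^+$ over $G\times[-1,1]$ is $|G|Q\widehat V(0)+O(Q^{1-c})$. By
\eqref{eq:typeI} with $d=1$, the regular pairs alone give the same expression.
The irregular pairs therefore contribute $O(Q^{1-c})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $\ff$ be a curve as in Theorem~\ref{thm:almostall}. Fix
$0<\tau'<\tau<\tau_n$ and $p_0$. Let $E$ be the closed set of $x\in I$ such that
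$\dist{p\ff(x)-\bg}\ge p^{-\tau'}$ for all primes $p>p_0$. Suppose that
$|E|>0$, and put $A=E\cap G$, so that $|A|\to|E|$.
Proposition~\ref{prop:variance}, Cauchy's inequality and Chebyshev's bound give
\begin{equation}\label{eq:lower}
\int_A\int_{-1}^1\phi(\xi)F(x,\xi)\,d\xi\,dx
=|A|\sum_pV(p/Q)+O(Q^{1-c})\gg\frac{|E|\,Q}{\log Q}.
\end{equation}
If $x+\xi/R\in E$ and $Q$ is large, then $F(x,\xi)=0$ by \eqref{eq:tangent}. By
continuity of translation in $L^1$, the remaining pairs
$(x,\xi)\in A\times[-1,1]$ have measure $o(1)$. Lemma~\ref{lem:sieve} shows that
the left-hand side of \eqref{eq:lower} is $o(Q/\log Q)$, a contradiction. Hence
$|E|=0$. A countable union over $p_0$ and $\tau'$ proves the theorem for such
curves.

Now let $\ff$ be a general nondegenerate map, and let $\bx_0\in U$ be a point
where the derivatives of orders $1,\ldots,l$ span $\RR^n$. Take an integer
$M>l$ and put
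\[
\mathbf c(t)=(t^{w_1},\ldots,t^{w_d}),\qquad w_j=M^{d+1}+M^{j-1}.
\]
Under this substitution the monomials of degree at most $l$ become distinct
powers of $t$, and all monomials of higher degree become higher powers. Every
nontrivial linear combination of the functions
$f_i(\bx_0+\mathbf c(t))-f_i(\bx_0)$ therefore vanishes to finite order at
$t=0$. So does the Wronskian of their derivatives. By Rolle's theorem, for all
$\bx$ near $\bx_0$ the corresponding Wronskian for the curve
$t\mapsto\ff(\bx+\mathbf c(t))$ has finitely many zeros in a fixed neighborhood
of zero. For each such $\bx$, the case of curves gives the conclusion at
$\bx+\mathbf c(t)$ for almost every small $t$. Fubini's theorem gives it almost
everywhere in a neighborhood of $\bx_0$. Countably many such neighborhoods
cover almost all of $U$.
\end{proof}

\end{document}
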